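\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Planar uniform algebras]{Isomorphic types of planar uniform algebras: \\ a martingale approach}
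\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct compact plane sets $K$ for which the rational function algebra $R(K)$ can be identified, as a Banach space, in terms of martingales with small increments. Each set is a disc with a sequence of round holes arranged along finite trees. The identification shows that the linear theory of the disc algebra does not extend to planar uniform algebras:
\begin{itemize}
\item[i)] For every $1<r\le 2$ there is a set $K$ such that all $p$-summing operators on $R(K)$ are $p$-integral if and only if $p \ge r$.
\item[ii)] In a family of sets whose holes have fixed centres, two algebras are linearly isomorphic if and only if the radii of the holes are comparable.
\item[iii)] For a suitable $K$ and every $2<s<\infty$, some operator $R(K) \to \ell_s$ is not $q$-summing for any finite $q$.
\end{itemize}
Thus the Mityagin--Pe\l czy\'nski theorem and Bourgain's theorem on operators into spaces of finite cotype both fail for $R(K)$, and there is no analogue of Milutin's theorem. The algebras $R(K)$ have continuum many isomorphic types, which cannot be classified by the orbits of a Polish group action. The same results hold for the bounded analytic functions on the interior of $K$.
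\end{abstract}

\maketitle

\addtolength{\parskip}{+1ex}

\section*{\bf Introduction}

Given a compact set $K \subset \C$, let $R(K)$ be the uniform closure on $K$ of the rational functions with poles off $K$, and let $A(K)$ be the algebra of continuous functions on $K$ which are analytic in its interior. Their structure as Banach spaces is well understood in two cases. When $R(K)=C(K)$ and $K$ is uncountable, Milutin's theorem \cite{Mi} says that the isomorphic type does not depend on $K$. When $K$ is a closed disc we get the disc algebra $A$, whose linear theory was developed by Pe\l czy\'nski, Bourgain, Kislyakov and others \cite{Bo,GK,Ki,Pe}. Many other sets give nothing new. If $K$ is bounded by finitely many disjoint smooth curves, Cauchy's formula shows that $R(K)$ is isomorphic to $A$, and Wojtaszczyk \cite{W1} proved that even the $c_0$-sum of countably many copies of $A$ is isomorphic to $A$. Moreover, the qualitative properties of $A$ extend to every plane set: $R(K)$ has Pe\l czy\'nski's property by Delbaen and Wojtaszczyk \cite{De,W2}, and the Dunford--Pettis property by Cima and Timoney \cite{CT}; see also Saccone \cite{Sa}. This leaves two basic problems. Do the theorems on absolutely summing operators, which are the quantitative core of the theory of $A$, hold for all planar algebras? And how many Banach spaces are there among the algebras $R(K) \neq C(K)$? We know of no published example in which such an algebra was shown to differ from $A$.

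We answer the first question in the negative, and we show that the answer to the second is continuum many. All spaces below are complex, $\simeq$ denotes linear isomorphism, $H^\infty = H^\infty(\D)$, and $p'$ is the exponent conjugate to $p$. The constants implicit in $\lesssim$ and $\sim$ are absolute. The results are the following.

\noindent \textbf{A. A martingale model.} Fix integers $m \ge 2$, $N \ge 1$ and a number $\theta > 0$. Let $\omega_1,\dots,\omega_N$ be independent and uniformly distributed on the $m$-th roots of unity. Every martingale with $M_0=0$ for the filtration they generate can be uniquely written as
$$M_{k+1} = M_k + \sum_{i=1}^{m-1} b_{k,i} \, (\theta \omega_{k+1})^i, \qquad 0 \le k < N,$$
where $b_{k,i}$ is a function of $\omega_1,\dots,\omega_k$. We write $X(m,N,\theta)$ for the space of these martingales with the norm $\max \{ \|M_N\|_\infty, \max_{k,i} \|b_{k,i}\|_\infty \}$. For $m=2$, its unit ball consists of the dyadic martingales which are bounded by $1$ and have increments bounded by $\theta$. We call the triple $(m,N,\theta)$ \emph{admissible} if $\theta \le 1/10$ and $N \theta^m \le 1$.

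\begin{ltheorem} \label{thmA}
Let $(m_j,N_j,\theta_j)_{j \ge 1}$ be admissible triples and put $X_j = X(m_j,N_j,\theta_j)$. One can remove from $\overline{\D}$ a sequence of open discs, with disjoint closures and accumulating only at $0$, so that the remaining set $K$ and its interior $\Omega$ satisfy $R(K)=A(K)$ and the following properties.
\begin{itemize}
\item[\emph{i)}] The identity of $X_j$ factors through $R(K)$, and also through $H^\infty(\Omega)$, by means of two operators whose norms have product $\lesssim m_j^2$.
\item[\emph{ii)}] If $m_j=2$ for all $j$, the discs are centred on the real axis and, with absolute constants,
$$R(K) \simeq c_0(A) \oplus \Big( \bigoplus_j X_j \Big)_{c_0}, \qquad H^\infty(\Omega) \simeq \ell_\infty(H^\infty) \oplus \Big( \bigoplus_j X_j \Big)_{\ell_\infty}.$$
\item[\emph{iii)}] The discs form finite clusters, one for each $j$. Their centres do not depend on $(\theta_j)$, and the radii in the $j$-th cluster are proportional to $\theta_j$.
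\end{itemize}
\end{ltheorem}

Domains whose holes shrink to a point, and the splitting of a function into its parts around well separated clusters, go back to Zalcman and Behrens \cite{Za,Be}. It is also a familiar principle in the theory of analytic capacity that a Cauchy integral over a Cantor set behaves like a martingale, see \cite{Ga,MTV}. Here we put a hole at every node of the tree and separate the generations so much that this principle gives an isomorphism in the supremum norm.

\noindent \textbf{B. Summing and integral operators.} Let $\pi_p$ and $\iota_p$ denote the $p$-summing and $p$-integral norms. The \emph{$\iota_p$--$\pi_p$ ratio} of a Banach space $X$ is
$$k_p(X) = \sup \big\{ \iota_p(T) : T \text{ is an operator on } X \text{ with } \pi_p(T) \le 1 \big\},$$
where the range of $T$ is an arbitrary Banach space. It equals $1$ for $C(S)$-spaces, and for every nonzero space when $p=2$. Mityagin and Pe\l czy\'nski \cite{MP} proved that every $p$-summing operator on the disc algebra is $p$-integral. More precisely (see also \cite[section 2]{Pe}),
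\begin{equation} \label{eq:MP} \tag{MP}
k_p(A) \lesssim p\,p' \qquad \text{for } 1<p<\infty.
\end{equation}
They used this to distinguish $A$ from algebras of several complex variables. Our second result shows that the theorem already fails in one variable, and that it can start to fail at any prescribed exponent below $2$.

\begin{ltheorem} \label{thmB}
For every $1<r \le 2$ there is a set $K$ as in theorem \ref{thmA} ii) with the following property. If $\cA$ is $R(K)$ or $H^\infty(\Omega)$ and $1<p<\infty$, then
$$\text{every $p$-summing operator on $\cA$ is $p$-integral} \quad \Longleftrightarrow \quad p \ge r.$$
\end{ltheorem}

The exponent $r$ is an isomorphic invariant. Hence these algebras are mutually non-isomorphic, and none of them is isomorphic to a complemented subspace of $A$. The negative half of the theorem comes from a trace argument, in the spirit of Rosenthal's uncomplemented subspace of $\ell_p \oplus \ell_2$ \cite{Rosenthal}. The positive half requires a projection adapted to an arbitrary measure on the tree, which can be very far from doubling. In the disc one twists the Riesz projection by an outer function. We use instead a linear feedback rule which reduces the error along the heavier branch at each node.

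\noindent \textbf{C. Isomorphic classification.} The growth of $k_p$ as $p \to 1$ carries much more information than a threshold. Put $n_j = 2^{3^{j+1}}$ and $\cP = \prod_{j \ge 1} [n_j,n_j^2]$. For $t \in \cP$, let $K_t$ be the set which theorem \ref{thmA} associates with the admissible triples $(2,2^{n_j},t_j 2^{-n_j})$, and let $\Omega_t$ be its interior. The holes of all these sets have the same centres, and $t_j$ is a dilation factor for the radii in the $j$-th cluster.

\begin{ltheorem} \label{thmC}
For $t,t' \in \cP$ the following are equivalent:
\begin{itemize}
\item[\emph{i)}] $R(K_t) \simeq R(K_{t'})$.
\item[\emph{ii)}] $H^\infty(\Omega_t) \simeq H^\infty(\Omega_{t'})$.
\item[\emph{iii)}] The radii are comparable, that is, $\sup_j |\log (t_j/t'_j)| < \infty$.
\end{itemize}
Moreover, if $R(K_t)$ is isomorphic to a complemented subspace of $R(K_{t'})$, then $\sup_j t_j/t'_j < \infty$. The same holds for $H^\infty(\Omega_t)$ and $H^\infty(\Omega_{t'})$.
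\end{ltheorem}

We deduce that continuum many planar algebras are pairwise incomparable under complemented embeddings, and that isomorphism of the algebras $R(K)$ is not Borel reducible to any Polish group action. Rochberg \cite{Ro1,Ro2} used the Banach--Mazur distance between the algebras of finitely connected domains to compare their conformal structures. In infinite connectivity we find that this distance can be infinite for domains which are $(1+\varepsilon)$-quasiconformally equivalent.

\noindent \textbf{D. Operators into spaces of finite cotype.} Bourgain \cite{Bo} proved that every operator from $A$ into a space of cotype $s$ is $q$-summing for all $q>s$, as happens for $C(S)$-spaces. Trees with more than two branches show that this theorem does not extend to the plane either. They also remove the restriction $p<2$ from the negative half of theorem \ref{thmB}.

\begin{ltheorem} \label{thmD}
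There is a set $K$ as in theorem \ref{thmA} such that the following hold for $\cA = R(K)$ and for $\cA = H^\infty(\Omega)$.
\begin{itemize}
\item[\emph{i)}] For every $p \in (1,\infty) \setminus \{2\}$, some $p$-summing operator on $\cA$ is not $p$-integral.
\item[\emph{ii)}] For every $2<s<\infty$, some bounded operator $\cA \to \ell_s$ is not $q$-summing for any $q<\infty$.
\end{itemize}
\end{ltheorem}

Theorem \ref{thmA} is proved in section \ref{sec:tree}, and theorems \ref{thmB}, \ref{thmC} and \ref{thmD} in the three sections after it. Apart from \eqref{eq:MP}, the proofs of these four theorems use only classical function theory and the basic theory of summing operators as in \cite{DF,DJT}.

\section{\bf A tree of holes and its martingales} \label{sec:tree}

Fix an admissible triple $(m,N,\theta)$ and let $\Gamma$ be the set of $m$-th roots of unity. Let $\cW$ be the set of words in the alphabet $\Gamma$ of length at most $N$, including the empty word $\emptyset$. It splits into the set $\cL = \Gamma^N$ of leaves and the set $\cT$ of words of length less than $N$. We write $|Q|$ for the length of $Q$, and $Q \succeq P$ if $P$ is an initial segment of $Q$. In this notation an element of $X = X(m,N,\theta)$ is an array $b = (b_{Q,i})$ with $Q \in \cT$ and $1 \le i < m$, and its martingale is
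$$M_\emptyset = 0, \qquad M_{Q\omega} = M_Q + \sum_{i=1}^{m-1} b_{Q,i} (\theta \omega)^i.$$
Since $M_Q$ is the average of the numbers $M_{Q\omega}$, we have
\begin{equation} \label{eq:norm}
\|b\|_X = \max \Big\{ \max_{Q,i} |b_{Q,i}|, \ \max_{Q \in \cW} |M_Q| \Big\}.
\end{equation}

We now place the tree in the plane. Put $\delta = (100 m^2 N)^{-1}$ and $\delta_Q = \delta^{|Q|}$, and define
$$z_\emptyset = 0, \qquad z_{Q\omega} = z_Q + \overline{\omega}\, \delta_Q, \qquad B_Q = \overline{D}(z_Q,2\delta_Q).$$
The \emph{holes} are the discs $\Delta_Q = D(z_Q,\theta \delta_Q)$ with $Q \in \cT$. Distinct elements of $\Gamma$ are at distance at least $4/m$. Therefore, for $P \in \cT$ and $\omega \neq \omega'$,
\begin{equation} \label{eq:geometry}
B_{P\omega} \subset B_P, \qquad \dist(z_P,B_{P\omega}) \ge 0.99\, \delta_P, \qquad \dist(B_{P\omega},B_{P\omega'}) \ge 3\delta_P/m.
\end{equation}
It follows that the discs $D(z_Q,\delta_Q/2)$, $Q \in \cT$, are pairwise disjoint and do not meet $B_V$ for any leaf $V$. We also have
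\begin{equation} \label{eq:sum}
\sum_{Q \succeq P\omega} \delta_Q \le \delta\, \delta_P \sum_{k \ge 0} (m\delta)^k \le 2 \delta\, \delta_P.
\end{equation}

Let $\cE^\infty$ be the space of bounded analytic functions on $\widehat{\C} \setminus \bigcup_Q \overline{\Delta_Q}$ which vanish at infinity, and let $\cE$ be the subspace of those which extend continuously to the boundary. Taking the principal part of the Laurent expansion around each hole, every $f \in \cE^\infty$ is uniquely written as
\begin{equation} \label{eq:laurent}
f = \sum_{Q \in \cT} f_Q, \qquad f_Q(z) = g_Q \Big( \frac{\theta \delta_Q}{z-z_Q} \Big), \qquad g_Q \in H^\infty, \quad g_Q(0)=0.
\end{equation}
Every such family $(g_Q)$ occurs, and $f \in \cE$ if and only if all the $g_Q$ belong to $A$. Put
$$\gamma = \max_Q \|g_Q\|_\infty, \qquad G_\emptyset = 0, \qquad G_{Q\omega} = G_Q + g_Q(\theta \omega).$$
By Schwarz's lemma,
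\begin{equation} \label{eq:schwarz}
|f_Q(z)| \le \gamma\, \theta \delta_Q / |z-z_Q|.
\end{equation}
The next lemma says that, seen from $B_V$, the holes outside $B_V$ contribute essentially the constant $G_V$.

\begin{lemma} \label{lem:ancestors}
If $V \in \cW$ and $z \in B_V$, then
$$\Big| \sum_{Q \in \cT, \ Q \not\succeq V} f_Q(z) - G_V \Big| \le \gamma.$$
\end{lemma}

\begin{proof}
Let $P$ be a proper initial segment of $V$ and let $\omega$ be the letter with $V \succeq P\omega$. The point $\zeta = (z-z_P)/\delta_P$ satisfies $|\zeta - \overline{\omega}| \le 2\delta$, so $|\theta/\zeta - \theta \omega| \le 3\theta\delta$. Since $|g_P'| \le 2\gamma$ on $D(0,1/2)$, we get
$$|f_P(z) - g_P(\theta\omega)| \le 6 \gamma \theta \delta.$$
Moreover, \eqref{eq:geometry}, \eqref{eq:sum} and \eqref{eq:schwarz} give
$$\sum_{\omega' \neq \omega} \ \sum_{Q \succeq P\omega'} |f_Q(z)| \le (m-1)\, \gamma \theta\, \frac{2\delta\, \delta_P}{3\delta_P/m} \le m^2 \gamma \theta \delta.$$
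Each $Q \not\succeq V$ appears in exactly one of these estimates. There are at most $N$ choices of $P$, and $N(6+m^2)\theta\delta \le 1$.
\end{proof}

\begin{proposition} \label{prop:cluster}
There is an isomorphism from $\cE^\infty$ onto $X \oplus_\infty \ell_\infty(\cT;H^\infty)$ which maps $\cE$ onto $X \oplus_\infty \ell_\infty(\cT;A)$. This map and its inverse have norm at most $5m$.
\end{proposition}

\begin{proof}
Let $f$ be as in \eqref{eq:laurent}. Inside the circle $|z-z_Q| = 2\theta\delta_Q$, the function $f-f_Q$ is the Cauchy integral of $f$ over that circle. Hence $|f-f_Q| \le 2\|f\|_\infty$ on $\overline{\Delta_Q}$, and so $\gamma \le 3\|f\|_\infty$. Lemma \ref{lem:ancestors} with $z=z_V$ then gives
$$|G_V| \le \|f\|_\infty + \gamma \le 4 \|f\|_\infty \qquad \text{for } V \in \cL.$$
Conversely, let $V \in \cT$ and $\theta\delta_V < |z-z_V| \le 2\theta\delta_V$. We have $|f_V(z)| \le \gamma$. The centres $z_Q$ with $Q \succeq V$, $Q \neq V$, are at distance at least $3\delta_V/4$ from $z$, so by \eqref{eq:sum} and \eqref{eq:schwarz} the corresponding terms add up to at most $3m\gamma\theta\delta \le \gamma$. Lemma \ref{lem:ancestors} yields $|f(z)| \le |G_V| + 3\gamma$, and the maximum principle gives
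$$\|f\|_\infty \le \max_{V \in \cW} |G_V| + 3\gamma.$$

Now write
$$g_Q(w) = \sum_{i=1}^{m-1} b_{Q,i} w^i + w^m h_Q(w), \qquad \|h\| = \max_Q \|h_Q\|_\infty.$$
The map $f \mapsto (b,h)$ is a linear bijection between the spaces in the statement. We have $|b_{Q,i}| \le \gamma$ and $\|h\| \le m\gamma$, while $\gamma \le m \max\{\|b\|_X,\|h\|\}$. If $M$ is the martingale of $b$, admissibility gives
$$|G_V - M_V| \le N\theta^m \|h\| \le \|h\| \qquad \text{for } V \in \cW.$$
Altogether, $\max\{\|b\|_X,\|h\|\} \le (4+3m)\|f\|_\infty$ and $\|f\|_\infty \le (2+3m) \max\{\|b\|_X,\|h\|\}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmA}]
Let $c_j = 2^{-j}$ and $\varepsilon_j = 4^{-j}/100$. The $j$-th cluster is the image under $z \mapsto c_j + \varepsilon_j z$ of the holes associated with $(m_j,N_j,\theta_j)$. We transport the spaces $\cE$ and $\cE^\infty$ by the same map and call them $\cE_j$ and $\cE_j^\infty$. The cluster lies in $D(c_j,2\varepsilon_j)$, and the discs $U_j = D(c_j,c_j/4)$ are pairwise disjoint. Let $K$ be the closed unit disc with all the clusters removed. Property iii) is clear, and the centres are real when all $m_j=2$.

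Given $f \in H^\infty(\Omega)$, let $F_j$ be the principal part of its Laurent expansion in the annulus $2\varepsilon_j < |z-c_j| < c_j/4$. Then $f-F_j$ extends analytically to $U_j$, and so $F_j$ extends to an element of $\cE_j^\infty$. Cauchy's formula on the circle $|z-c_j|=4\varepsilon_j$ and the maximum principle give, as above,
\begin{equation} \label{eq:Fj}
\|F_j\|_\infty \le 3 \sup \big\{ |f(z)| : z \in \Omega, \ |z-c_j| \le 4\varepsilon_j \big\}.
\end{equation}
On the other hand, Schwarz's lemma shows that any $F \in \cE_j^\infty$ satisfies $|F| \le 2^{-j} \|F\|_\infty$ outside $U_j$. Therefore, for any bounded sequence $F_j \in \cE_j^\infty$, the series $\sum_j F_j$ converges locally uniformly in $\Omega$ and
\begin{equation} \label{eq:glue}
\sum_j |F_j(z)| \le 2 \sup_j \|F_j\|_\infty \qquad \text{for } z \in \Omega.
\end{equation}
The function $f_0 = f - \sum_j F_j$ is bounded by $7\|f\|_\infty$. It extends analytically across each cluster, with the same bound, and then across the origin. By \eqref{eq:Fj}, \eqref{eq:glue} and the uniqueness of Laurent expansions, $f \mapsto (f_0,(F_j)_j)$ is an isomorphism
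$$H^\infty(\Omega) \simeq H^\infty \oplus \Big( \bigoplus_j \cE_j^\infty \Big)_{\ell_\infty}.$$
If $f \in A(K)$, then $F_j \in \cE_j$, and \eqref{eq:Fj} applied to $f-f(0)$ shows that $\|F_j\|_\infty \to 0$. Whenever $F_j \in \cE_j$ and $\|F_j\|_\infty \to 0$, the series $\sum_j F_j$ converges uniformly on $K$ by \eqref{eq:glue}. Thus the same map gives
$$A(K) \simeq A \oplus \Big( \bigoplus_j \cE_j \Big)_{c_0}.$$
Polynomials are dense in $A$, and by \eqref{eq:laurent} rational functions with poles at the centres of the holes are dense in $\cE_j$. Hence $A(K) = R(K)$. Properties i) and ii) now follow from proposition \ref{prop:cluster}, after collecting the copies of $A$ and of $H^\infty$.
\end{proof}

\section{\bf Summing and integral operators} \label{sec:ratio}

Throughout this section $1<p<\infty$. We begin with some standard properties of $k_p$, whose short proofs we include. If $X$ is a subspace of $C(S)$ and $\lambda$ is a finite positive measure on the compact space $S$, we write $X_p(\lambda)$ for the closure of $X$ in $L_p(\lambda)$.

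\begin{lemma} \label{lem:kp}
The $\iota_p$--$\pi_p$ ratio has the following properties.
\begin{itemize}
\item[\emph{i)}] $k_p(X)<\infty$ if and only if every $p$-summing operator on $X$ is $p$-integral. If $u: X \to Z$ and $v: Z \to X$ satisfy $vu = \mathrm{id}_X$, then $k_p(X) \le \|u\| \|v\| k_p(Z)$.
\item[\emph{ii)}] If $X \subset C(S)$, then $k_p(X)$ is the infimum of the constants $\kappa$ with the following property. For every finite positive measure $\lambda$ on $S$ there are a positive measure $\Lambda$ of the same mass and an operator $\Phi: L_p(\Lambda) \to X_p(\lambda)$ with $\|\Phi\| \le \kappa$ and $\Phi f = f$ for $f \in X$.
\item[\emph{iii)}] $k_p \big( (\bigoplus_j Z_j)_{c_0} \big) = \sup_j k_p(Z_j)$.
\item[\emph{iv)}] $k_p(X^{**}) \le k_p(X)$.
\end{itemize}
\end{lemma}

\begin{proof}
i) If $\pi_p(T_n) \le 1$ and $\iota_p(T_n) \ge 4^n$, the operator $(2^{-n}T_n)_n$ into the $\ell_1$-sum of the ranges is $p$-summing and not $p$-integral. The converse is trivial, and the second assertion follows by writing $T = (Tv)u$.

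ii) Suppose that $\kappa$ has the property and $\pi_p(T) \le 1$. By Pietsch's theorem, $T$ extends to a contraction $\widetilde{T}$ on $X_p(\lambda)$ for some probability $\lambda$. Then $T$ is the composition of the natural maps $X \to L_\infty(\Lambda) \to L_p(\Lambda)$ with $\widetilde{T}\Phi$, so $\iota_p(T) \le \kappa$. Conversely, let $\kappa > k_p(X)$. By homogeneity we may assume that $\lambda$ is a probability. The natural map from $X$ into the reflexive space $X_p(\lambda)$ has $p$-summing norm at most $1$, hence $p$-integral norm less than $\kappa$. As $L_\infty$-spaces are injective, it extends to an operator on $C(S)$ of $p$-summing norm at most $\kappa$. Pietsch's theorem applied to this extension gives $\Lambda$ and $\Phi$.

iii) One inequality follows from i). For the other, embed $Z_j$ isometrically in some $C(S_j)$ and let $S$ be the one-point compactification of the disjoint union of the $S_j$. Given $\lambda$ on $S$, apply ii) to its restriction to each $S_j$, leave the mass at infinity unchanged, and take the direct sum of the operators obtained.

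iv) The ideal of $p$-integral operators is maximal, so $k_p$ can be computed with operators into finite-dimensional spaces $F$. When one of the spaces $Y,Z$ is finite-dimensional, trace duality gives the isometric identities
$$\Pi_p(Y,Z)^* = I_{p'}(Z,Y^{**}), \qquad I_p(Y,Z)^* = \Pi_{p'}(Z,Y^{**}),$$
see \cite[section 17]{DF} and \cite[chapter 6]{DJT}. Applying them twice, $\Pi_p(X,F)^{**} = \Pi_p(X^{**},F)$ and $I_p(X,F)^{**} = I_p(X^{**},F)$. The bitranspose of the identity map $\Pi_p(X,F) \to I_p(X,F)$ is therefore the corresponding identity map for $X^{**}$, and it has the same norm.
\end{proof}

\begin{corollary} \label{cor:transfer}
In the situation of theorem \ref{thmA} ii), both $\cA = R(K)$ and $\cA = H^\infty(\Omega)$ satisfy
$$\sup_j k_p(X_j) \lesssim k_p(\cA) \lesssim p\,p' + \sup_j k_p(X_j).$$
\end{corollary}

\begin{proof}
The first inequality follows from lemma \ref{lem:kp} i). Put $Z = c_0(A) \oplus_\infty (\bigoplus_j X_j)_{c_0}$. By \eqref{eq:MP} and lemma \ref{lem:kp} iii), the second inequality holds for $Z$, and hence for $R(K)$. By the F.~and M.~Riesz theorem, $H^\infty$ is isometric to a $1$-complemented subspace of $A^{**}$. Thus $\ell_\infty(H^\infty) \oplus_\infty (\bigoplus_j X_j)_{\ell_\infty}$ is $1$-complemented in $Z^{**}$, and lemma \ref{lem:kp} iv) applies.
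\end{proof}

It remains to estimate $k_p(X)$ for $X = X(m,N,\theta)$. Let $S$ be the disjoint union of $\cT \times \{1,\dots,m-1\}$ and $\cW$. By \eqref{eq:norm}, the map $b \mapsto (b,M)$ embeds $X$ isometrically in $C(S)$. The array $b$ is thus recorded twice, once directly and once through its martingale. The lower bound says that neither record can be decoded at a bounded cost.

Given $1 \le n \le N$, define $u: X \to \C^n$ by
\begin{equation} \label{eq:u}
(ub)_k = m^{-k} \sum_{|Q|=k} b_{Q,1}, \qquad 0 \le k < n.
\end{equation}
Let $\nu$ be the uniform probability on $\cL$. Orthogonality of the characters of $\Gamma$ gives $\theta (ub)_k = \int M \overline{\omega}_{k+1} \, d\nu$, and therefore
\begin{equation} \label{eq:bessel}
\theta \|ub\|_\infty \le \|M\|_{L_1(\nu)}, \qquad \theta \|ub\|_2 \le \|M\|_{L_2(\nu)}.
\end{equation}
For $y \in \C^n$, let $b^y$ be the array with $b^y_{Q,1} = y_{|Q|}$ when $|Q|<n$ and all other entries zero. Then $ub^y = y$, and the martingale of $b^y$ is
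\begin{equation} \label{eq:My}
M^y_Q = \theta \sum_{k < \min(n,|Q|)} y_k\, \omega_{k+1} \qquad \text{for } Q = \omega_1 \omega_2 \cdots \omega_{|Q|}.
\end{equation}

\begin{proposition} \label{prop:lower}
Let $1 \le n \le N$ and put $a = \theta n^{1/p}$ and $c = \theta n^{1/2}$. Then
$$k_p(X(m,N,\theta)) \ge \begin{cases} \frac14 \min\{a,1/c\} & \text{if } p<2, \\[2pt] \frac14 \min\{c,1/a\} & \text{if } p>2. \end{cases}$$
\end{proposition}

\begin{proof}
Let $S_k = \{(Q,1) : |Q|=k\} \subset S$. Let $\lambda$ be the measure of mass $2$ which is the sum of $\nu$ and the average of the uniform probabilities on $S_0,\dots,S_{n-1}$. Let $Y$ be $\C^n$ with the norm
$$\|y\|_Y = \max \big\{ n^{-1/p} \|y\|_p, \ \theta \|y\|_s \big\},$$
where $s=\infty$ if $p<2$ and $s=2$ if $p>2$. By Jensen's inequality and \eqref{eq:bessel}, $\|ub\|_Y \le \|(b,M)\|_{L_p(\lambda)}$. Let $\kappa > k_p(X)$. Lemma \ref{lem:kp} ii) gives a measure $\Lambda$ of mass $2$ on $S$ and an operator $U: L_p(\Lambda) \to Y$ with $\|U\| \le \kappa$ and $U(b,M) = ub$ for all $b \in X$. Define operators on $\C^n$ by
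$$V_1 y = U(b^y,0), \qquad V_2 y = U(0,M^y).$$
Their sum is the identity, so $n \le |\tr V_1| + |\tr V_2|$. Let $(e_k)$ be the canonical basis of $\C^n$ and let $\eta$ be a vector of independent random signs. Note that $\tr V = \EE \sum_k \eta_k (V\eta)_k$ for every operator $V$ on $\C^n$.

Suppose that $p<2$. Since $b^{e_k}$ is the indicator function of $S_k$, H\"older's inequality gives
$$|\tr V_1| \le \frac{1}{\theta} \sum_k \|V_1 e_k\|_Y \le \frac{\kappa}{\theta} \sum_k \Lambda(S_k)^{1/p} \le \frac{2\kappa\, n^{1/p'}}{\theta} = \frac{2\kappa n}{a}.$$
By \eqref{eq:My} we have $\EE |M^\eta_Q|^2 \le c^2$ for every $Q$. As $\|y\|_1 \le n\|y\|_Y$,
$$|\tr V_2| \le n\, \EE \|V_2 \eta\|_Y \le \kappa n \Big( \int_{\cW} \EE |M^\eta|^p \, d\Lambda \Big)^{1/p} \le 2\kappa n c.$$
Hence $1 \le 2\kappa (1/a + c)$.

Suppose that $p>2$. Since $|b^\eta| \le 1$ and $|M^{e_k}| \le \theta$ pointwise,
$$|\tr V_1| \le \frac{\sqrt{n}}{\theta}\, \EE \|V_1\eta\|_Y \le \frac{2\kappa n}{c}, \qquad |\tr V_2| \le n^{1/p} \sum_k \|V_2 e_k\|_Y \le 2\kappa n a.$$
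Hence $1 \le 2\kappa(1/c + a)$.
\end{proof}

We turn to the upper bound for $m=2$. Reading off the array $b$ and ignoring $M$ does not work. If the measure favours one child at every node, the martingale rebuilt from $b$ may drift by as much as $N\theta$. We correct the drift with the help of the second record. The weights which pay for this correction are found by backward induction on the tree, as in the Bellman function method \cite{NT}.

\begin{proposition} \label{prop:upper}
Let $(2,N,\theta)$ be admissible and $X = X(2,N,\theta)$. Then $k_p(X) \lesssim 1 + \theta N^{1/p}$ for $1<p \le 2$. For $p>2$, $k_p(X)$ is bounded by a constant which depends only on $p$.
\end{proposition}

\begin{proof}
We first record that, for all $x,v \in \C$,
\begin{equation} \label{eq:step}
\tfrac12 \big( |x+\theta(v-x)|^p + |x-\theta(v-x)|^p \big) \le (1+\alpha)|x|^p + \beta |v|^p,
\end{equation}
where $\alpha = 2\theta^2$ and $\beta = 2\theta^p$ if $p \le 2$, and $\alpha = \beta = C_p \theta^2$ if $p>2$. Indeed, for $p \le 2$ concavity bounds the left side by
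$$\big( |x|^2 + \theta^2 |v-x|^2 \big)^{p/2} \le \big( (1+2\theta^2)|x|^2 + 2\theta^2 |v|^2 \big)^{p/2} \le (1+2\theta^2)|x|^p + 2\theta^p |v|^p.$$
For $p>2$, Taylor's formula bounds it by $|x|^p + \frac12 p(p-1)(|x|+|y|)^{p-2}|y|^2$ with $y = \theta(v-x)$, and we have $|y| \le \theta(|x|+|v|)$.

Here $\Gamma = \{1,-1\}$ and $S$ is the disjoint union of $\cT$ and $\cW$. Let $\lambda$ be a probability on $S$. For $Q \in \cW$, let $\sigma_Q$ be the total mass of the points of $S$ labelled by $Q$. There are two such points if $Q \in \cT$ and one if $Q$ is a leaf.

\emph{The weights.} We define numbers $\rho_Q \ge 0$ starting from the leaves, where $\rho_Q = \sigma_Q$. If $Q \in \cT$ and $\rho$ is known at its two children, choose $\epsilon_Q \in \{1,-1\}$ so that the children $Q^+ = Q\epsilon_Q$ and $Q^- = Q(-\epsilon_Q)$ satisfy $\rho_{Q^+} \ge \rho_{Q^-}$. Put $s_Q = \rho_{Q^+} + \rho_{Q^-}$ and $d_Q = \rho_{Q^+} - \rho_{Q^-}$, and define
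$$\rho_Q = \sigma_Q + (1+\alpha)s_Q - \theta d_Q, \qquad \tau_Q = \beta s_Q + \theta d_Q.$$
Since $\rho_Q \le \sigma_Q + (1+\alpha)s_Q$, the sum of $\rho$ over any one generation is at most $(1+\alpha)^N \le e^{\alpha N}$. The terms $\theta d_Q$ cancel in $\rho_Q + \tau_Q = \sigma_Q + (1+\alpha+\beta)s_Q$. Summing this identity over $\cT$, we obtain
\begin{equation} \label{eq:mass}
\rho_\emptyset + \sum_{Q \in \cT} \tau_Q = 1 + (\alpha+\beta) \sum_{Q \in \cT} s_Q \le 1 + (\alpha+\beta) N e^{\alpha N}.
\end{equation}

\emph{The projection.} Let $(\varphi,\psi) \in C(S)$, with $\varphi$ defined on $\cT$ and $\psi$ on $\cW$. Starting from $M_\emptyset = 0$, define recursively for $Q \in \cT$
$$v_Q = \psi_Q + \epsilon_Q \varphi_Q, \qquad b_Q = \epsilon_Q (v_Q - M_Q), \qquad M_{Q\omega} = M_Q + \theta \omega\, b_Q.$$
Then $\Phi(\varphi,\psi) = (b,M)$ is a linear map from $C(S)$ to $X$. We have $b_Q = \varphi_Q + \epsilon_Q(\psi_Q - M_Q)$, so induction on $|Q|$ shows that $\Phi$ is the identity on $X$.

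\emph{The estimate.} Fix $Q \in \cT$ and drop the subscript from $s_Q$, $d_Q$ and $v_Q$. We have $M_{Q^\pm} = M_Q \pm \theta(v-M_Q)$. In particular $M_{Q^+} = (1-\theta)M_Q + \theta v$ is a convex combination. By convexity and \eqref{eq:step},
\begin{align*}
\rho_{Q^+} |M_{Q^+}|^p + \rho_{Q^-} |M_{Q^-}|^p & = d\, |M_{Q^+}|^p + \tfrac12 (s-d) \big( |M_{Q^+}|^p + |M_{Q^-}|^p \big) \\
& \le d \big( (1-\theta)|M_Q|^p + \theta |v|^p \big) + (s-d) \big( (1+\alpha)|M_Q|^p + \beta |v|^p \big) \\
& \le (\rho_Q - \sigma_Q) |M_Q|^p + \tau_Q |v|^p.
\end{align*}
We sum over $Q \in \cT$. The terms with $\rho$ telescope, and since $M_\emptyset = 0$ we are left with
$$\sum_{Q \in \cW} \sigma_Q |M_Q|^p \le \sum_{Q \in \cT} \tau_Q |v_Q|^p.$$
Using $|b_Q| \le |v_Q| + |M_Q|$ and $|v_Q| \le |\varphi_Q| + |\psi_Q|$, it follows that
$$\|\Phi(\varphi,\psi)\|_{L_p(\lambda)}^p \le 2^{p-1} \sum_{Q \in \cT} (\sigma_Q + \tau_Q) |v_Q|^p \le 4^{p-1} \sum_{Q \in \cT} (\sigma_Q + \tau_Q) \big( |\varphi_Q|^p + |\psi_Q|^p \big).$$
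By \eqref{eq:mass}, the measure which gives mass $\sigma_Q + \tau_Q$ to both copies of each $Q \in \cT$ has total mass at most
$$\Theta = 4 + 2(\alpha+\beta) N e^{\alpha N}.$$
It is therefore dominated by $\Theta \Lambda$ for some probability $\Lambda$ on $S$, and lemma \ref{lem:kp} ii) yields $k_p(X) \le 4\Theta^{1/p}$. Finally, recall that $N\theta^2 \le 1$. If $p \le 2$ we get $\Theta \le 4 + 8e^2 N\theta^p$, and if $p>2$ we get $\Theta \le 4 + 4C_p e^{C_p}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmB}]
Apply theorem \ref{thmA} with $m_j = 2$, $\theta_j = 1/(10j)$ and $N_j = \lfloor \theta_j^{-r} \rfloor$. These triples are admissible because $r \le 2$. If $p \ge r$, then $\theta_j N_j^{1/p} \le 1$, and proposition \ref{prop:upper} gives $\sup_j k_p(X_j) < \infty$. If $p<r$, fix $p<q<r$ and apply proposition \ref{prop:lower} to $X_j$ with $n = \lfloor \theta_j^{-q} \rfloor$. As $j \to \infty$ we have $a \sim \theta_j^{1-q/p} \to \infty$ and $c \le \theta_j^{1-q/2} \to 0$, so $k_p(X_j) \to \infty$. The theorem follows from corollary \ref{cor:transfer} and lemma \ref{lem:kp} i).
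\end{proof}

\begin{remark}
The estimates are also quantitative in finite connectivity. Take $N$ large, $m=2$, $\theta = N^{-3/4}$ and $p' = \log N$. Proposition \ref{prop:lower} with $n=N$ gives $k_p(X) \gtrsim N^{1/4}$, whereas $k_p(A) \lesssim \log N$. By proposition \ref{prop:cluster}, there are domains bounded by fewer than $2^N$ circles whose algebras are at Banach--Mazur distance $\gtrsim N^{1/4}/\log N$ from the disc algebra.
\end{remark}

\section{\bf Isomorphic classification} \label{sec:class}

Recall that $n_1 = 512$ and $n_{j+1} = n_j^3$. For $t \in \cP$ we have $N_j = 2^{n_j}$, $\theta_j = t_j/N_j$ and $n_j \le t_j \le n_j^2$. Since $t_j^2 \le n_j^4 \le N_j^{1/2}$, these triples are admissible. The point of the rapid growth of $(n_j)$ is that each cluster is detected by its own exponent $p$.

\begin{proof}[Proof of theorem \ref{thmC}]
Let $\cA_t$ stand for either $R(K_t)$ or $H^\infty(\Omega_t)$, and define $p_j \in (1,2)$ by $p_j' = n_j$. We claim that
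\begin{equation} \label{eq:recover}
k_{p_j}(\cA_t) \sim t_j \qquad \text{for all } j \ge 1 \text{ and } t \in \cP.
\end{equation}
Observe that $\theta_i N_i^{1/p_j} = t_i 2^{-n_i/n_j}$ for all $i$ and $j$. For $i=j$ this equals $t_j/2$, while $(\theta_j N_j^{1/2})^{-1} = N_j^{1/2}/t_j \ge t_j$. Proposition \ref{prop:lower} with $n = N_j$ gives $k_{p_j}(X_j) \ge t_j/8$. For $i<j$ we have
$$t_i 2^{-n_i/n_j} \le n_{j-1}^2 \le t_j,$$
and for $i>j$ we have $n_i/n_j \ge n_i^{2/3}$, so that
$$t_i 2^{-n_i/n_j} \le n_i^2\, 2^{-n_i^{2/3}} \le 1.$$
By proposition \ref{prop:upper}, $\sup_i k_{p_j}(X_i) \lesssim t_j$. Since also $p_j p_j' \le 2n_j \le 2t_j$, the claim follows from corollary \ref{cor:transfer}.

If $\cA_t$ is isomorphic to a complemented subspace of $\cA_{t'}$, lemma \ref{lem:kp} i) gives $k_p(\cA_t) \le C k_p(\cA_{t'})$ with $C$ independent of $p$. Then $\sup_j t_j/t_j' < \infty$ by \eqref{eq:recover}. This proves the last assertion of the theorem, and also that each of i) and ii) implies iii).

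Conversely, the map $b \mapsto b$ from $X(2,N,\theta)$ to $X(2,N,\theta')$ multiplies the martingale by $\theta'/\theta$, so its norm is at most $\max\{1,\theta'/\theta\}$. Under iii), the spaces $X_j$ associated with $t$ and $t'$ are thus uniformly isomorphic. Theorem \ref{thmA} ii) now gives i) and ii).
\end{proof}

For the next corollary, we equip the set of nonempty compact subsets of $\C$ with the Hausdorff metric. The equivalence relation used in part ii) comes from Rosendal \cite{Rosendal}. It was reduced to isomorphism of general separable Banach spaces by Ferenczi and Galego \cite{FG}.

\begin{corollary} \label{cor:complexity}
The following statements hold, and they remain true with $H^\infty$ of the interior in place of $R$.
\begin{itemize}
\item[\emph{i)}] There are continuum many $t \in \cP$ such that none of the corresponding algebras $R(K_t)$ is isomorphic to a complemented subspace of another.
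\item[\emph{ii)}] The relation $R(K) \simeq R(K')$ between compact plane sets is not Borel reducible to the orbit equivalence relation of any Borel action of a Polish group.
\item[\emph{iii)}] For every $\varepsilon>0$ there are $t,t' \in \cP$ such that $R(K_t) \not\simeq R(K_{t'})$, although a $(1+\varepsilon)$-quasiconformal homeomorphism of the plane maps $K_t$ onto $K_{t'}$.
\end{itemize}
\end{corollary}

\begin{proof}
i) Take continuum many infinite subsets of $\mathbb{N}$ with finite pairwise intersections. To each such set $I$ associate the sequence with $t_j = n_j^2$ for $j \in I$ and $t_j = n_j$ otherwise, and apply the last assertion of theorem \ref{thmC}.

ii) On $\prod_j \{1,\dots,j\}$, consider the relation $\sup_j |x_j - y_j| < \infty$. Every $K_\sigma$ equivalence relation is Borel reducible to it \cite{Rosendal}. This includes the relation $E_1$ of eventual agreement of sequences of points of the Cantor set, which by the theorem of Kechris and Louveau \cite{KL} is not Borel reducible to the orbit relation of any Borel action of a Polish group. Put $t(x)_j = 2^{x_j} n_j$. Then $t(x) \in \cP$ and $x \mapsto K_{t(x)}$ is continuous. By theorem \ref{thmC}, this map reduces the above relation to isomorphism of the algebras.

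iii) Let $t_j = n_j$ for all $j$, and let $t'_j$ be $n_j$ for $j<J$ and $n_j^2$ for $j \ge J$. The algebras are not isomorphic by theorem \ref{thmC}. The discs $D(z_Q,\delta_Q/2)$ of all the clusters, after being placed in $\D$, are pairwise disjoint. Choose in each of them an affine coordinate $\zeta$ in which it is the unit disc, so that the hole of $K_t$ is $|\zeta| < 2\theta_j$. Consider the map which is $\zeta |\zeta|^{a_j-1}$ for $2\theta_j \le |\zeta| \le 1$, where $a_j = \log(2\theta'_j)/\log(2\theta_j)$, which is linear in the hole, and which is the identity outside these discs. It is a quasiconformal homeomorphism taking $K_t$ onto $K_{t'}$, with dilatation $\sup_j 1/a_j$. We have $a_j = 1$ for $j<J$ and $1 - a_j \lesssim (\log n_j)/n_j$ for all $j$. It suffices to take $J$ large.
\end{proof}

\begin{remark}
Since $\sup_j n_j^2\, 2^{-n_j/p'} < \infty$ for each fixed $p$, proposition \ref{prop:upper} shows that every $p$-summing operator on $R(K_t)$ is $p$-integral, for all $1<p<\infty$ and $t \in \cP$. So the classification problem remains just as complicated among the planar algebras which satisfy the qualitative Mityagin--Pe\l czy\'nski theorem.
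\end{remark}

\section{\bf Operators into spaces of finite cotype} \label{sec:cotype}

For $m=2$, admissibility restricts the total variance $N\theta^2$ to be at most $1$. With more branches, the Taylor terms of order less than $m$ around each hole all have mean zero over the children. This allows much deeper trees.

\begin{proof}[Proof of theorem \ref{thmD}]
Apply theorem \ref{thmA} to an enumeration of all the admissible triples
$$(m,N,\theta) = (m,l^m,1/l), \qquad m \ge 2, \quad l \ge 10,$$
with $m$ and $l$ integers. Write $X_{m,l}$ for the corresponding martingale spaces.

i) If $p<2$, take $m=2$ and fix $p<q<2$. If $p>2$, take $m=3$ and fix $2<q<\min\{p,3\}$. Apply proposition \ref{prop:lower} with $n = \lfloor l^q \rfloor \le l^m$, so that $a \sim l^{q/p-1}$ and $c \sim l^{q/2-1}$. In both cases $k_p(X_{m,l}) \to \infty$ as $l \to \infty$. By theorem \ref{thmA} i) and lemma \ref{lem:kp} i), some $p$-summing operator on $\cA$ is not $p$-integral.

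ii) Consider the operator $u: X_{m,l} \to \ell_s^N$ defined by \eqref{eq:u} with $n=N$. We have $\|ub\|_\infty \le \|b\|$, and $\|ub\|_2 \le l \|b\|$ by \eqref{eq:bessel}. Hence $\|u\| \le l^{2/s}$. Regard the vectors $b^{e_k}$, $0 \le k < N$, as functions on $S$. At a point of $\cT \times \{1,\dots,m-1\}$ at most one of them is nonzero, and its value is $1$. At a point of $\cW$ we have
$$\sum_k |M^{e_k}|^m \le N\theta^m = 1$$
by \eqref{eq:My}. Thus this family has weak $\ell_m$ norm at most $1$. Since $ub^{e_k} = e_k$, we conclude that $\pi_m(u) \ge N^{1/m} = l$.

By theorem \ref{thmA} i), composing $u$ with a map from $\cA$ onto $X_{m,l}$ gives an operator $T: \cA \to \ell_s^N$ with
$$\pi_m(T) \gtrsim m^{-2}\, l^{1-2/s}\, \|T\|.$$
As $s>2$, for each $m$ we may take $l$ large and normalize to obtain an operator $T_m$ from $\cA$ into a finite-dimensional $\ell_s$-space with $\|T_m\| \le 2^{-m}$ and $\pi_m(T_m) \ge m$. The operator $T_* = (T_m)_{m \ge 2}$ maps $\cA$ boundedly into the $\ell_s$-sum of these spaces, which is $\ell_s$. For any $q<\infty$ and all $m \ge \max\{q,2\}$,
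$$\pi_q(T_*) \ge \pi_q(T_m) \ge \pi_m(T_m) \ge m.$$
Hence $T_*$ is not $q$-summing.
\end{proof}

\begin{remark}
The gain $l^{1-2/s}$ disappears at $s=2$. Our examples therefore do not decide whether the cotype $2$ case of Bourgain's work \cite{Bo} survives in the plane, namely whether $R(K)^*$ always has cotype $2$ and every operator from $R(K)$ to $\ell_1$ is $2$-summing. By theorem \ref{thmD}, a proof cannot go through the statement for targets of arbitrary finite cotype, nor through the Mityagin--Pe\l czy\'nski theorem.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Be} M.~Behrens. The corona conjecture for a class of infinitely connected domains. {\em Bull. Amer. Math. Soc.}, 76:387--391, 1970.

\bibitem{Bo} J.~Bourgain. New Banach space properties of the disc algebra and $H^\infty$. {\em Acta Math.}, 152:1--48, 1984.

\bibitem{CT} J.~A. Cima and R.~M. Timoney. The Dunford--Pettis property for certain planar uniform algebras. {\em Michigan Math. J.}, 34:99--104, 1987.

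\bibitem{DF} A.~Defant and K.~Floret. {\em Tensor norms and operator ideals}. North-Holland, Amsterdam, 1993.

\bibitem{De} F.~Delbaen. The Pe\l czy\'nski property for some uniform algebras. {\em Studia Math.}, 64:117--125, 1979.

\bibitem{DJT} J.~Diestel, H.~Jarchow, and A.~Tonge. {\em Absolutely summing operators}. Cambridge University Press, Cambridge, 1995.

\bibitem{FG} V.~Ferenczi and E.~M. Galego. Some equivalence relations which are Borel reducible to isomorphism between separable Banach spaces. {\em Israel J. Math.}, 152:61--82, 2006.

\bibitem{GK} T.~W. Gamelin and S.~V. Kislyakov. Uniform algebras as Banach spaces. In {\em Handbook of the geometry of Banach spaces, Vol.~I}, pages 671--706. North-Holland, Amsterdam, 2001.

\bibitem{Ga} J.~Garnett. {\em Analytic capacity and measure}. Lecture Notes in Mathematics 297. Springer, Berlin, 1972.

\bibitem{KL} A.~S. Kechris and A.~Louveau. The classification of hypersmooth Borel equivalence relations. {\em J. Amer. Math. Soc.}, 10:215--242, 1997.

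\bibitem{Ki} S.~V. Kislyakov. Absolutely summing operators on the disc algebra. {\em St. Petersburg Math. J.}, 3:705--774, 1992.

\bibitem{MTV} J.~Mateu, X.~Tolsa, and J.~Verdera. The planar Cantor sets of zero analytic capacity and the local $T(b)$-theorem. {\em J. Amer. Math. Soc.}, 16:19--28, 2003.

\bibitem{Mi} A.~A. Milutin. Isomorphism of the spaces of continuous functions over compact sets of the cardinality of the continuum. {\em Teor. Funktsii Funktsional. Anal. i Prilozhen.}, 2:150--156, 1966.

\bibitem{MP} B.~S. Mityagin and A.~Pe\l czy\'nski. On the non-existence of linear isomorphisms between Banach spaces of analytic functions of one and several complex variables. {\em Studia Math.}, 56:175--186, 1976.

\bibitem{NT} F.~Nazarov and S.~Treil. The hunt for a Bellman function: applications to estimates for singular integral operators and to other classical problems of harmonic analysis. {\em St. Petersburg Math. J.}, 8:721--824, 1997.

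\bibitem{Pe} A.~Pe\l czy\'nski. {\em Banach spaces of analytic functions and absolutely summing operators}. CBMS Regional Conference Series in Mathematics 30. Amer. Math. Soc., Providence, 1977.

\bibitem{Ro1} R.~Rochberg. Almost isometries of Banach spaces and moduli of planar domains. {\em Pacific J. Math.}, 49:445--466, 1973.

\bibitem{Ro2} R.~Rochberg. Deformation of uniform algebras on Riemann surfaces. {\em Pacific J. Math.}, 121:135--181, 1986.

\bibitem{Rosendal} C.~Rosendal. Cofinal families of Borel equivalence relations and quasiorders. {\em J. Symbolic Logic}, 70:1325--1340, 2005.

\bibitem{Rosenthal} H.~P. Rosenthal. On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables. {\em Israel J. Math.}, 8:273--303, 1970.

\bibitem{Sa} S.~F. Saccone. The Pe\l czy\'nski property for tight subspaces. {\em J. Funct. Anal.}, 148:86--116, 1997.

\bibitem{W1} P.~Wojtaszczyk. On projections in spaces of bounded analytic functions with applications. {\em Studia Math.}, 65:147--173, 1979.

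\bibitem{W2} P.~Wojtaszczyk. On weakly compact operators from some uniform algebras. {\em Studia Math.}, 64:105--116, 1979.

\bibitem{Za} L.~Zalcman. Bounded analytic functions on domains of infinite connectivity. {\em Trans. Amer. Math. Soc.}, 144:241--269, 1969.

\end{thebibliography}

\end{document}
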